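\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\soc}{\operatorname{soc}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\prop}{\mathcal{P}}
\newcommand{\tang}{\mathcal{T}}

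\begin{document}

\begin{abstract}
We determine which irreducible smooth representations of $GL_n$ over a non-archimedean local field of characteristic other than two admit a Klyachko model. The answer is an explicit rank condition on the Zelevinsky multisegment. Equivalently, the representations with a model are parametrized by the irreducible components of a variety of commuting pairs of matrices.
\end{abstract}

\title{Classification of the representations of $GL_n$ with a Klyachko model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Over a finite field, the mixed Whittaker--symplectic models of Klyachko contain each irreducible representation of $GL_n$ exactly once \cite{Kl,IS}. Over a non-archimedean local field an irreducible representation occurs at most once \cite{OS2}, and the unitary ones do occur \cite{OS1,MOS}. But already $GL_3$ has a representation with no model \cite{HR}. In this paper we determine exactly which irreducible representations occur.

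The statement needs some notation. Let $F$ be a non-archimedean local field of characteristic other than two. Put $G_n=GL_n(F)$ and $\nu=|\det|$, and let $U_r\subset G_r$ be the upper unitriangular group. For $n=r+2k$ put
\[
H_{r,2k}=\left\{\begin{pmatrix}u&*\\0&h\end{pmatrix}:u\in U_r,\ h\in Sp_{2k}(F)\right\}.
\]
A generic character $\psi$ of $U_r$ defines a character of $H_{r,2k}$. An irreducible representation \emph{admits the Klyachko model} $\mathcal M_{r,2k}=\Ind_{H_{r,2k}}^{G_n}\psi$ if it embeds in this space.

Fix a base point $\rho$ on each cuspidal line, and write $[b,e]$ for the segment $\{\nu^b\rho,\dots,\nu^e\rho\}$. Let $\mm=\Delta_1+\dots+\Delta_N$ be a multisegment, with $\Delta_u=[b_u,e_u]$, and let $Z(\mm)$ be the irreducible representation attached to it by Zelevinsky \cite{Ze}. Let $r(\mm)$ be the sum, over the segments of odd length, of the integers $d$ such that $\rho$ is a representation of $G_d$. Write $u\prec v$ if $\Delta_u$ and $\Delta_v$ are on the same line and
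\[
b_u<b_v\le e_u+1\le e_v .
\]
Define three spaces of complex $N\times N$ matrices, spanned by matrix units:
\begin{align*}
A_0&=\langle E_{uv}: u\prec v,\ b_v-b_u\text{ even}\rangle,\\
A_1&=\langle E_{uv}: u\prec v,\ b_v-b_u\text{ odd}\rangle,\\
B&=\langle E_{uv}: \Delta_v\subset\Delta_u,\ e_u=e_v,\ b_v-b_u\text{ odd}\rangle .
\end{align*}
For a matrix $a$, let $a_\prec$ be obtained by erasing the entries $a_{uv}$ with $u\not\prec v$. We say that $\prop(\mm)$ holds if, for some $y\in A_1$, the linear map
\[
A_1\oplus A_1\oplus B\longrightarrow A_0,\qquad (a,a',g)\longmapsto (ya+a'y+yg-gy)_\prec
\]
is onto. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\pi$ be an irreducible smooth representation of $G_n$, with contragredient $Z(\mm)$. Then $\pi$ admits the model $\mathcal M_{r,2k}$ if and only if $r=r(\mm)$ and $\prop(\mm)$ holds.
\end{theorem}

If the two blocks of $H_{r,2k}$ are interchanged, as in \cite{HR,MOS}, the same criterion applies with $\pi=Z(\mm)$.

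The answer also has a geometric form. Let $V=V^0\oplus V^1$ be a finite dimensional vector space graded by cuspidal representations. Consider the variety of commuting pairs of operators $(x,y)$ on $V$ with
\begin{equation}\label{eq:variety}
xV_\rho\subset V_{\nu\rho},\quad yV_{\nu\rho}\subset V_\rho,\quad xV^0=V^1,\quad xV^1\subset V^0,\quad yV^j\subset V^j .
\end{equation}
The Jordan blocks of $x$ form a multisegment $\mm$, and every $\mm$ occurs for exactly one choice of the graded dimensions of $V^0$ and $V^1$. The pairs of type $\mm$ form an irreducible subset $\Lambda_\mm$.

\begin{theorem}\label{thm:comp}
The contragredient of $Z(\mm)$ admits a Klyachko model if and only if the closure of $\Lambda_\mm$ is an irreducible component of the variety \eqref{eq:variety}.
\end{theorem}

Beyond the unitary dual, Mitra \cite{Mi} classified the representations of $G_4$ and $G_6$ with a symplectic model, and Mitra, Offen and Sayag \cite{MOS} classified the ladder representations with a Klyachko model. The latter paper proves, under a combinatorial hypothesis, that a symplectic model forces the Langlands multisegment to be of Speh type. Further cases of the hypothesis are proved in \cite{Sha}. For irreducible representations we obtain the conclusion without it.

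\begin{corollary}\label{cor}
The existence of a Klyachko model depends only on the integers describing the multisegment, and not on $F$ or on the cuspidal lines. An irreducible representation with a symplectic model has a Langlands multisegment of the form $\mathfrak n+\nu\mathfrak n$.
\end{corollary}

\begin{remark}
The space $B$ vanishes when $r=0$. It is responsible for most of the work in the mixed case. For instance, $\prop$ fails for $[0,1]+[2]$, and $B$ makes it hold for $[0,1]+[1]+[2]$. For $[0,1]+[1,2]+[2]+[3]$ it fails again: the image is a line in the plane $A_0$, although each of the two coordinates is nonzero on it.
\end{remark}

Several ingredients come from earlier work. For the symplectic model and Iwahori-spherical representations, Shtotland \cite{Sh} expressed distinction as a condition on Ext groups of perverse sheaves. Proposition \ref{prop:sheaf} below extends such a criterion to all Klyachko models and all cuspidal supports, by a different proof. Conditions on generic commuting matrices were used by Lapid and M\'inguez \cite{LM} in the study of parabolic induction, and Droschl \cite{Dr} applied vanishing cycles to that problem. Changing the orientation of a quiver to study its conormal variety is a method of Lusztig \cite{Lu} and of Kashiwara and Saito \cite{KSa}.

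The paper is arranged as follows. Notation is fixed in \S\ref{sec:not}. In \S\ref{sec:sheaf} we reduce the problem to a property of a point in a space of quiver representations, which we call being essential. In \S\ref{sec:comp} we reduce both theorems to the statement that an essential point satisfies $\prop$. Operations on essential points are studied in \S\ref{sec:ops}, and that statement is proved by induction in \S\ref{sec:ind}.

\section{Notation}\label{sec:not}

\subsection{Coloured quiver representations}
We place the cuspidal lines that occur far apart in $\zz$, so that $V$ is $\zz$-graded. Let $\Omega$ be an orientation of the graph with vertices $\zz$ and edges $\{i,i+1\}$. The \emph{linear} orientation is $i\to i+1$. Let $E$ be the space of representations of $\Omega$ on $V$, with its action of $\GG=\prod GL(V_i)$. For $x\in E$ let $O_x$ be its orbit and $C_x$ the closure of the conormal bundle of $O_x$. A conormal vector $X=(x,y)$ is a module over the preprojective algebra, that is, a graded module over a polynomial ring in two variables of degrees $\pm1$. Its simple modules are denoted by $S_i$.

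A \emph{colouring} is a graded decomposition $V=V^+\oplus V^-$, with involution $\sigma$. A map is \emph{even} if it preserves colours and \emph{odd} if it interchanges them. Let $E^\sigma\subset E$ and $\KK\subset\GG$ consist of the even elements. Put
\[
\Lambda=\{(x,y): x\in E^\sigma,\ y\text{ is odd and conormal to }O_x\}.
\]
The part $\Lambda_x$ of $\Lambda$ over $\KK x$ is smooth and irreducible, and there are finitely many such parts. A \emph{general} point is one outside a suitable countable union of proper closed subsets.

In the linear orientation a representation is a graded $\cc[x]$-module. We write $(b,t)$ for the indecomposable module supported on $[b,t-1]$, and we let $\tau(b,t)=(b+1,t+1)$. Then
\begin{equation}\label{eq:hom}
\Hom((b',t'),(b,t))\ne0\iff b\le b'<t\le t',\qquad \Ext^1(V,V')=\Hom(V',\tau V)^* .
\end{equation}
The conormal space at $x$ is $A=\Hom(V,\tau V)$. It has a basis $E_{uv}$ indexed by the pairs $u\prec v$. We write $A_0$ and $A_1$ for its even and odd parts, $\End(V)_1$ for the odd endomorphisms of the $\cc[x]$-module $V$, and $c=xy$.

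Let $x_\mm$ be the representation with summands $(b_u,e_u+1)$, coloured by $(-1)^{b_u}$. For it, $A_0$ and $A_1$ are the spaces of the introduction, and $\End(V)_1=xA_1\oplus B$. The $E_{uv}$ with $b_v=e_u+1$, which are killed by $x$, contribute nothing to the truncated products. Hence $\prop(\mm)$ says that
\begin{equation}\label{eq:W}
A_0=cA_1+[\End(V)_1,y]\qquad\text{for general }y\in A_1 .
\end{equation}
In this formula $cA_1$ may be replaced by $A_1c$, because $ca-ac=[y,xa]$.

\subsection{Essential points}
The simple $\GG$-equivariant perverse sheaves on $E$ are the sheaves $\IC_x$ of the orbits $O_x$. Each has its stalks and costalks in degrees of a single parity \cite{Lu0}. For a semisimple equivariant complex $\FF$ put
\[
M(\FF)=\Ext^*_\KK(\cc_{E^\sigma},\FF)=H^*_\KK(E^\sigma,i^!\FF).
\]
The stabilizers in $\GG$ and in $\KK$ are connected and have even equivariant cohomology. So the long exact sequences attached to the orbit stratifications split into short ones (compare \cite{Ka}). This has two consequences.
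\begin{itemize}
\item[(P1)] Elements of $M(\FF)$ and of $\Ext^*_\GG(\FF,\FF')$ that are defined over an invariant open set extend to the whole space.
\item[(P2)] The maps $\Ext^*_\GG(\IC_x,\FF)\to H^*_{\GG_x}(i_x^!\FF)$ and $\Ext^*_\GG(\FF,\IC_x)\to H^*(\FF_x)^*$ are onto.
\end{itemize}
For $x\in E^\sigma$ the stalk of $i^!\IC_x$ at $x$ is one dimensional. The image in it of an element of $M(\IC_x)$ is called the \emph{germ} of that element.

We say that $x\in E^\sigma$ is \emph{essential} if $\gamma\alpha$ has zero germ whenever $\FF\not\cong\IC_x$ is simple, $\alpha\in M(\FF)$ and $\gamma\in\Ext_\GG^*(\FF,\IC_x)$. By (P1) this may be tested on any invariant neighbourhood of $x$. It is preserved by the duality $V\mapsto V^*$.

\subsection{Microlocalization}\label{sec:mu}
Let $\mu$ be Sato's microlocalization along $E^\sigma$. Up to a fixed shift it preserves perversity, and $\mu\FF$ is supported in the singular support of $\FF$ \cite[\S5.4, \S10.3]{KS}. So $\mu\FF$ is supported in $\Lambda$ when $\FF$ is $\GG$-equivariant.

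Near $x$ there are $\sigma$-equivariant analytic coordinates in which $O_x$ and $E^\sigma$ are linear. In these coordinates $\mu\IC_x$ is a shifted constant sheaf on $\Lambda_x$. Consequently, for $\alpha\in M(\IC_x)$ and any $X\in\Lambda_x$,
\begin{equation}\label{eq:germ}
\alpha\text{ has nonzero germ}\iff \mu(\alpha)_X\ne0 .
\end{equation}

\section{Reduction to perverse sheaves}\label{sec:sheaf}

In this section the orientation is linear. We prove the following.

\begin{proposition}\label{prop:sheaf}
The contragredient of $Z(\mm)$ admits the model $\mathcal M_{r,2k}$ if and only if $r=r(\mm)$ and $x_\mm$ is essential.
\end{proposition}

Let $\LL$ be the direct image on $E$ of the constant sheaf on the variety of pairs consisting of $x\in E$ and an $x$-stable complete graded flag. Write $\LL=\bigoplus_\mm L(\mm)\otimes\IC_{x_\mm}$ and $\HH=\Ext^*_\GG(\LL,\LL)$. We use the following standard equivalence \cite{BK,BrK,VV}; see also \cite{Gu}. The representations of finite length with cuspidal support $\dim V$ are equivalent to the finite dimensional nilpotent $\HH$-modules, and $Z(\mm)$ corresponds to $L(\mm)$. The equivalence is compatible with parabolic induction and with formal unramified twists.

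We describe the models by a family of representations and construct a second family geometrically. We then show that the two families agree, by comparing them in codimension one.

\subsection{The family defined by the models}
Put $\mathcal W_r=\ind_{U_r}^{G_r}\psi^{-1}$ and $\mathcal X_{2k}=C_c^\infty(Sp_{2k}(F)\backslash G_{2k})$. By duality and induction in stages, $\pi$ admits $\mathcal M_{r,2k}$ if and only if its contragredient is a quotient of $\mathcal W_r\times\mathcal X_{2k}$.

Given a list of segments, let $\Theta$ be the torus of their unramified twists. Let $W$ be the group that permutes the inertially equivalent ones.

\begin{lemma}\label{lem:free}
Each nonzero Bernstein component of $\mathcal W_r$ (resp.\ $\mathcal X_{2k}$), viewed as a Hecke algebra module, is free of finite rank over $\cc[\Theta]^W$, for a list of segments $\Delta$ of length one (resp.\ two). Its generic fibre is the product of the $Z(\Delta)$.
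\end{lemma}

\begin{proof}
Let $\rho_1\otimes\dots\otimes\rho_l$ vary over the unramified twists of a cuspidal datum. As a module over the ring of functions on this torus, the Hecke module is the corresponding part of the Jacquet module. For $\mathcal W_r$ it is free of rank one, since the Jacquet module of a Gelfand--Graev representation is that of the Levi subgroup \cite{BH}.

For $\mathcal X_{2k}$, filter by the orbits of the parabolic subgroup, which are described in \cite[\S\S3--4]{MOS}. An orbit has a cuspidal contribution only if it is given by an involution $w$ of the blocks. A fixed block would require a cuspidal representation with a symplectic model, which \cite{OS2} excludes. An involution without fixed points contributes the ring of functions on
\[
\Theta_w=\{\rho_{w(i)}=\nu\rho_i\text{ for all }i<w(i)\}.
\]
The nonempty $\Theta_w$ are distinct irreducible varieties of the same dimension. Hence the module embeds in the sum of its localizations at their generic points, and the ideal of their union kills it. Each $\Theta_w$ is a copy of $\Theta$, and the Bernstein centre maps onto $\cc[\Theta]^W$, as one sees on power sums. So the module is an iterated extension of free $\cc[\Theta]^W$-modules.

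In both cases the weights of the generic fibre are the shuffles of the segments, each occurring once. This identifies the fibre.
\end{proof}

It follows that $Z(\mm)$ is a quotient of $\mathcal W_r\times\mathcal X_{2k}$ if and only if it is a quotient of one of its fibres. A fibre is labelled by a multisegment $\mm_0$, with segments of length one and two, such that $r(\mm_0)=r$.

Fix $\mm_0$. Pull the family back to the product of the two tori and complete it at $\mm_0$. We get a free module $N'$ over $R=\cc[[s_1,s_2,\dots]]$, where there is one variable for each segment. It is a lattice in the irreducible product $\mathbf V$ of the generically twisted segment representations.

Let $\pp$ be a prime of height one in $R$. By \cite{Ze}, the reduction at $\pp$ of a lattice in $\mathbf V$ is irreducible unless $\pp=(s_u-s_v)$ with $u\prec v$. In that case it has two distinct constituents. In one of them, $L_\pp$, the segments $\Delta_u$ and $\Delta_v$ are kept. In the other, $L'_\pp$, they are replaced by their union and intersection. We call $\pp$ odd or even according to the parity of $b_v-b_u$.

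\begin{lemma}\label{lem:head}
The head of $N'_\pp$ is $L_\pp$ if $\pp$ is odd, and $L'_\pp$ if $\pp$ is even.
\end{lemma}

\begin{proof}
We may check this at a general closed point of the divisor. There the remaining segments lie on other cuspidal lines and can be ignored \cite[Theorem 1.1]{MOS}. Normalize $b_u=0$. There are five cases.

For $[0]\prec[1]$, only the generic constituent $Z([0]+[1])$ is a quotient of $\mathcal W_r$. For $[0]\prec[1,2]$, the fibre is $Z([0])\times Z([1,2])$, with head $Z([0]+[1,2])$. For $[0,1]\prec[2]$, it is $Z([2])\times Z([0,1])$, with head $Z([0,2])$. For $[0,1]\prec[1,2]$ and $[0,1]\prec[2,3]$, the representations $Z([0,2]+[1])$ and $Z([0,1]+[2,3])$ have no symplectic model \cite[Theorems 1.1 and 1.2]{MOS}.
\end{proof}

\subsection{The geometric family}
Let $V$ be the coloured space of $x_0=x_{\mm_0}$. Let $V^0$ be the sum over $i$ of the parts of $V_i$ of colour $(-1)^i$, and let $V^1$ be the sum of the other parts. Consider the open set
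\[
\mathcal S=\{x\in E^\sigma: xV^0=V^1\}.
\]
Its $\KK$-orbits are those of certain points $x_\mm$, all with $r(\mm)=r(\mm_0)$. Every $x_\mm$ arises in this way from exactly one $\mm_0$. Put $M_{\mathcal S}=H^*_\KK(\mathcal S,i^!\LL)$, which is an $\HH$-module.

\begin{lemma}\label{lem:quot}
The module $L(\mm)$ is a quotient of $M_{\mathcal S}$ if and only if $x_\mm$ lies in $\mathcal S$ and is essential.
\end{lemma}

\begin{proof}
By parity, $M_{\mathcal S}$ has a filtration with one layer $H^*_{\KK_x}(i_x^!\LL)$ for each orbit $\KK x\subset\mathcal S$. Isomorphic summands of $x$ have the same colour, so $\KK_x$ contains a Levi subgroup of $\GG_x$. By (P2) the layer is therefore generated by an element of its $\IC_x$-component with nonzero germ. So only the $L(\mm)$ with $x_\mm\in\mathcal S$ can be quotients.

The radical of $M_{\mathcal S}$ is spanned by the images of the morphisms of positive degree between simple perverse sheaves. By the description of the layers, it contains every element of the $\IC_x$-component with zero germ. Hence it contains the whole $\IC_x$-component if and only if one of its elements has nonzero germ. By (P1), this happens if and only if $x$ is not essential.
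\end{proof}

Let $S^+$ be the affine space obtained by adding to $x_0$ all maps $V^1\to V^0$ of degree one. Then $\mathcal S=\KK\times^{\KK_{x_0}}S^+$. The torus $\TT$ that scales the summands of $x_0$ is maximal in $\KK_{x_0}$. So
\[
N=H^*_\TT(S^+,i^!\LL)
\]
is a direct sum of shifted copies of $M_{\mathcal S}$. We complete it, and identify the completion of $H^*_\TT(\mathrm{pt})$ with $R$.

\begin{lemma}\label{lem:geom}
The module $N$ is a free $R$-lattice in $\mathbf V$. The head of $N_\pp$ is $L_\pp$ if $\pp$ is odd, and $L'_\pp$ if $\pp$ is even.
\end{lemma}

\begin{proof}
Before completion, $N$ is the equivariant Borel--Moore homology of the variety of pairs consisting of $x\in S^+$ and an $x$-stable flag. Put $U=V^0\cap\ker x_0$ and
\[
Y=\{x\in E: xU=0,\ \ x=x_0\text{ as maps }V^0\to V/V^0,\ \ x^2V^0\subset V^0\}.
\]
Given the second condition the third is linear, so $Y$ is an affine space. Conjugation by $1+h$, with $h:V^1\to V^0$ of degree zero, identifies $Y$ with the product of $S^+$ and the space of such $h$. So we may replace $S^+$ by $Y$.

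The subgroup of $\GG$ that preserves $U\subset V^0$ and the isomorphism $V^0/U\cong V/V^0$ acts on $Y$. Its orbits on flags are given by the induced flags on $U$, $V^0/U$ and $V/V^0$, up to $GL(U)\times GL(V^0/U)$. Each orbit is thus an iterated affine bundle over a flag variety. The points of $Y$ that preserve a given flag form an affine space, possibly empty. Hence the homology is even and $N$ is free.

Extend $S^+$ to a $\TT$-stable transverse slice $S$ to $O_{x_0}$, contracting to $x_0$. The weights of $S$ are the $s_u-s_v$ with $u\prec v$, up to sign, and $S^+$ consists of the even ones. Enlarging supports gives maps
\[
H^*_\TT(i_{x_0}^!\LL)\longrightarrow N\longrightarrow H^*_\TT(S,\LL)=H^*_\TT(i_{x_0}^*\LL).
\]
By the localization theorem, the generic fibres have one weight for each shuffle of the segments, so they are $\mathbf V$. By the same theorem, the first map is an isomorphism at odd $\pp$ and the second at even $\pp$.

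By (P2) the module on the left is generated by its $\IC_{x_0}$-component, and this component of $L'_\pp$ is zero. So its head at $\pp$ is $L_\pp$. The module on the right is its dual. Its reduction at $\pp$ therefore has socle $L_\pp$ and head $L'_\pp$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:sheaf}}
At each prime $\pp$ of height one, $N_\pp$ and $N'_\pp$ have the same simple head, and it occurs once in their reductions. Scale $N_\pp$ so that it lies in $N'_\pp$ but not in $\pp N'_\pp$. Its image in the reduction of $N'_\pp$ contains that constituent, and so it is the whole reduction. Thus $N_\pp$ and $N'_\pp$ are homothetic.

Since $R$ is factorial and both lattices are free, $N\cong N'$. So the fibre at $\mm_0$ has the same irreducible quotients as $M_{\mathcal S}$. Lemma \ref{lem:quot} completes the proof. \qed

\section{Reduction to the property $\prop(\mm)$}\label{sec:comp}

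The two theorems follow from the next two statements.

\begin{proposition}\label{prop:suff}
Let $x\in E^\sigma$, in the linear orientation. If \eqref{eq:W} holds, then the closure of $\Lambda_x$ is an irreducible component of $\Lambda$. If this closure is a component, then $x$ is essential.
\end{proposition}

\begin{proposition}\label{prop:nec}
If $x_\mm$ is essential, then $\prop(\mm)$ holds.
\end{proposition}

\subsection{The propositions imply Theorems \ref{thm:main} and \ref{thm:comp}}
The variety \eqref{eq:variety} is the open part of $\Lambda$ over $\mathcal S$, and $\Lambda_\mm=\Lambda_{x_\mm}$. By Propositions \ref{prop:suff} and \ref{prop:nec}, the following are equivalent: $\prop(\mm)$ holds; the closure of $\Lambda_\mm$ is a component; $x_\mm$ is essential. Now apply Proposition \ref{prop:sheaf}.

\subsection{Proof of Proposition \ref{prop:suff}}
Assume \eqref{eq:W}, and suppose that $\Lambda_x$ lies in the closure of another part $\Lambda_{x'}$. Then $\dim\Lambda_{x'}>\dim\Lambda_x$. Let $X=(x,y)$ be general in $\Lambda_x$, and let $X_m=(x_m,y_m)\in\Lambda_{x'}$ tend to $X$. The tangent space at $X_m$ to the full conormal bundle of $O_{x'}$ is
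\[
T_m=\{(\dot x,\dot y):\dot x\in[\operatorname{Lie}\GG,x_m],\ \ [\dot x,y_m]+[x_m,\dot y]=0\}.
\]
It has dimension $\dim E$ and contains the tangent space to $\GG X_m$. It is stable under the involution $(\dot x,\dot y)\mapsto(\sigma\dot x\sigma,-\sigma\dot y\sigma)$, and the fixed subspace is the tangent space to $\Lambda_{x'}$. It is also stable under left multiplication by $x_my_m$, since this operator commutes with $x_m$ and $y_m$.

Pass to a subsequence so that $T_m$ has a limit $T_\infty$. Whitney's condition (a) holds at a general point, so $T_\infty$ contains the tangent space to $\Lambda_x$, and in particular $0\oplus A_1$. It is stable under $c$, so it contains $0\oplus cA_1$. It contains the tangent space to $\GG X$, and in particular $0\oplus[\End(V),y]$.

By \eqref{eq:W}, $T_\infty$ contains $0\oplus A$. Together with the tangent space to $\GG X$, this spans the tangent space to the conormal bundle of $O_x$. So $T_\infty$ equals the latter space, by dimension. Comparing fixed subspaces gives $\dim\Lambda_{x'}=\dim\Lambda_x$, a contradiction.

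Now let the closure of $\Lambda_x$ be a component, and let $X$ be general in it. Near $X$ the variety $\Lambda$ is smooth and equal to $\Lambda_x$. By \S\ref{sec:mu}, the stalks $(\mu\FF)_X$ of all the simple perverse sheaves $\FF$ are concentrated in one and the same degree. A morphism $\gamma:\FF\to\IC_x[d]$ with $\FF\not\cong\IC_x$ is zero unless $d>0$. So $\mu(\gamma)_X=0$, and $x$ is essential by \eqref{eq:germ}. \qed

\section{Operations on essential points}\label{sec:ops}

The goal of this section is Lemma \ref{lem:rev}, which allows us to change the orientation freely. Orientations are arbitrary unless we say otherwise.

\subsection{Smooth maps}

\begin{lemma}\label{lem:smooth}
Let $Z\subset E$ be a smooth, locally closed, $\GG$-stable subvariety containing $x\in E^\sigma$. Let $f:Z/\GG\to E'/\GG'$ be a smooth morphism to another stack of quiver representations, induced by a functor. Put $x'=f(x)$ and assume that $f^{-1}(O_{x'})=O_x$. If $x$ is essential, then so is $x'$.
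\end{lemma}

\begin{proof}
We may shrink $E$ so that the inclusion $j$ of $Z$ is closed. Suppose that $\FF'$, $\alpha'$ and $\gamma'$ show that $x'$ is not essential. The complex $j_*f^!\FF'$ is semisimple and contains no shift of $\IC_x$, while $j_*f^!\IC_{x'}$ is a shift of $\IC_x$. The functor carries colourings to colourings, and the induced map of stacks of coloured representations is smooth. So $\alpha'$ pulls back to a class $\alpha\in M(j_*f^!\FF')$. Its composite with $j_*f^!\gamma'$ has nonzero germ.
\end{proof}

We record three instances. In each of them $x$ is essential, and hence so is the resulting point.

\smallskip
\noindent(a) \emph{Removing a summand.} Let $V=\Delta^m\oplus V'$, where $\Delta$ is indecomposable and $\Hom(\Delta,V')=\Ext^1(V',\Delta)=0$. Let $Z$ be the locus of representations of this shape, with $V'$ variable, and let $f$ be the quotient by $\Delta^m$. Then $V'$ is essential. The dual statement holds as well. In particular we may remove the summands $S_i$ at a source or a sink $i$. In the linear orientation we may remove, one type at a time, all summands with $b<b_0$ and all summands with $t>t_0$.

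\smallskip
\noindent(b) \emph{Reflection.} If $i$ is a source and $V$ has no summand $S_i$, the Bernstein--Gelfand--Ponomarev reflection at $i$ is an isomorphism of open substacks.

\smallskip
\noindent(c) \emph{Isolating an edge.} Fix an edge $U\to U'$. Let $Z$ be the locus where the parts of the representation on the two sides of the edge are isomorphic to those of $x$. Their automorphism groups act on $U$ and $U'$ through the stabilizers $P$ and $P'$ of two flags, because the indecomposables containing an end vertex form a chain under $\Hom$. So $Z/\GG$ maps smoothly to $\Hom(U,U')/(P\times P')$. This is an open substack for the linear orientation, with injective arrows before the edge and surjective arrows after it. The resulting representation has $\dim U+\dim U'-\rk(U\to U')$ summands.

\smallskip
We shall also need to separate beginnings of segments from ends.

\begin{lemma}\label{lem:stretch}
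In the linear orientation, an essential point remains essential when every summand $(b,t)$ is replaced by $(3b,3t+1)$.
\end{lemma}

\begin{proof}
Inserting an invertible arrow gives an isomorphism of open substacks. It remains to replace an arrow $U\to U'$ by a factorization $U\hookrightarrow U''\twoheadrightarrow U'$. Let $m=\dim U''-\dim U'$.

Let $Y$ be the new stack, with only the surjectivity imposed. Up to the action of a unipotent group, $Y$ is a vector bundle over the product of the old stack and $BGL_m$. So the groups $\Ext^*_\GG$ and $M$ on $Y$, for complexes pulled back from the old stack, are generated by pulled back classes and Chern classes. On the open part of $Y$ where $U\to U''$ is injective, the orbits are the preimages of the old orbits, and the simple perverse sheaves are pullbacks. By parity, all classes on this open part extend to $Y$. Chern classes of positive degree kill germs. So if the new point is not essential, neither is the old one.
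\end{proof}

\subsection{Reversing an edge}
Let $\Omega'$ be obtained from $\Omega$ by reversing an edge $e$. We interchange the colours on one side of $e$. Then $\KK$ and $\Lambda$ are the same for the two orientations. For $X\in\Lambda_x$ let $x'$ be its restriction to $\Omega'$. We call $x$ \emph{reversible at $e$} if $C_{x'}=C_x$ for general $X\in\Lambda_x$. This means that $x'$ has the same isomorphism type as for a general point of $C_x$, colours being ignored. In that case $\Lambda_x$ and $\Lambda_{x'}$ have the same general points.

\begin{lemma}\label{lem:fourier}
If $x$ is essential and reversible at $e$, then $x'$ is essential.
\end{lemma}

\begin{proof}
Write $E=E_1\oplus E_2$, where $E_2$ belongs to $e$, and let $\FF\mapsto\widehat\FF$ be the Fourier transform in $E_2$. It is an equivalence of equivariant categories. Up to a shift it takes $\cc_{E^\sigma}$ to the analogous sheaf for $\Omega'$. It takes $\IC_x$ to $\IC_{x'}$, since $C_x=C_{x'}$ \cite[\S6]{KSa}. By \eqref{eq:germ} it suffices to show that $\mu\widehat\FF\cong\mu\FF$, naturally in $\FF$ and up to a shift.

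We argue with $\mathcal D$-modules. Let $a_t$ multiply the odd part of $E$ by $t$. Then $\mu\FF$ is the Fourier transform, in the odd variables, of the nearby cycles of $a_t^*\FF$ at $t=0$. The transform in $E_2$ commutes with nearby cycles in $t$, as it is an automorphism of the Weyl algebra that does not involve $t$. It turns $a_t$ into the map that multiplies the odd part of $E_1$ by $t$ and the dual of the odd part of $E_2$ by $t^{-1}$. Compose this map with multiplication by $t$ on $E_2^*$, which is induced by a torus in $\KK$. The result is the map $a_t$ for $\Omega'$. Taking the remaining Fourier transform gives the isomorphism.
\end{proof}

\begin{lemma}\label{lem:rev}
An essential point is reversible at every edge.
\end{lemma}

\begin{proof}
By (c) we may assume that the orientation is linear, that the edge is $V_{p-1}\to V_p$, and that all summands satisfy $b\le p\le t$. The type of $x'$ is determined by the ranks of the maps that $y$ induces from the steps of the flag in $V_p$ to the quotients of $V_{p-1}$ by the steps of its flag. These are the ranks of the submatrices of $(y_{uv})$ formed by the summands with $b\ge b_0$ and $t\le t_0$. By (a), those summands again form an essential point. So it is enough to prove the following.

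\smallskip
$(*)$ \emph{If $x$ is essential and all its summands satisfy $b\le p\le t$, then $y:V_p\to V_{p-1}$ has the same rank for general $y\in A_1$ as for general $y\in A$.}

\smallskip
We use induction on the number $m$ of summands, and then on $\dim V$. Thus we may assume the lemma for edges $U\to U'$ with $\dim U+\dim U'-\rk(U\to U')<m$. Let $a$ and $\ell$ be the first and last vertices in the support of $V$.

\emph{Case 1: some summand has $t<\ell$.} Then $p<\ell$ and $\dim V_{\ell-1}<m$. By induction and Lemma \ref{lem:fourier} we may reverse the last edge, remove the summands $S_\ell$ by (a), and reverse the edge again. We obtain an essential point with $m$ summands. On general modules, whether $y$ is odd or unrestricted, the effect is to divide by the kernel of $y$ on $V_\ell$. The map $y:V_p\to V_{p-1}$ is unchanged.

Now $y$ is injective on $V_\ell$, so its kernel on $V_p$ is killed by $x^{\ell-p}$. This kernel is therefore unchanged when we remove the summands with $t=\ell+1$. We have decreased $m$ or $\dim V$, and $(*)$ follows by induction.

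\emph{Case 2: some summand has $b>a+1$.} This is dual to Case 1.

\emph{Case 3: all summands have $b\in\{a,a+1\}$ and $t\in\{\ell,\ell+1\}$.} We may assume that $a<\ell$. The relation $\prec$ holds exactly between the summands $(a,\ell)$ and the summands $(a+1,\ell+1)$. Apply Lemma \ref{lem:smooth} to the composite $V_a\to V_\ell$, on the open set where the first arrow is injective, the last is surjective and the others are invertible. (If $\ell=a+1$ there is nothing to do.) We are reduced to a single even map $x:U\to U'$. Let $K$ be its kernel and $Q$ its cokernel, with coloured dimensions $k^\pm$ and $q^\pm$.

If $(*)$ fails, then a general odd map $Q\to K$ does not have maximal rank. After interchanging colours if necessary, this means that
\[
k^-<q^+\qquad\text{and}\qquad q^-<k^+ .
\]
Let $\widetilde E$ be the smooth variety of pairs $(x'',H)$, where $H\subset U'$ has dimension $\rk x+1$ and contains the image of $x''$. Let $\FF$ be the direct image on $E$ of its constant sheaf. Let $\alpha\in M(\FF)$ be the class of the component of $\widetilde E^\sigma$ on which, over $x$, the line $H/xU$ has colour $+$.

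Over the slice $\Hom(K,Q)$ at $x$, the variety $\widetilde E$ is the total space of $K^*\otimes\mathcal O(-1)$ on $\mathbb P(Q)$. The chosen component is the total space of $(K^+)^*\otimes\mathcal O(-1)$ on $\mathbb P(Q^+)$. Restrict $\alpha$ to the slice and forget supports. Its image in $H^*(\FF_x)=H^*(\mathbb P(Q))$ is
\[
\pm h^{\,q^-+k^-},
\]
where $h$ is the hyperplane class. This is nonzero because $k^-<q^+$.

The summands of $\FF$ that are shifts of $\IC_x$ contribute to the stalk only classes coming from the costalk. These are multiples of the Euler class $\pm h^{\dim K}$. Since $q^-<k^+$, they lie in higher degree than our class. So the component of $\alpha$ in some other simple summand has nonzero image in the stalk. By (P2), a suitable $\gamma$ makes the germ of $\gamma\alpha$ nonzero. This contradicts the assumption that $x$ is essential.
\end{proof}

\subsection{Good modules}\label{sec:good}
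Call a module $X$ \emph{good} if it is a general point of $\Lambda_x$ for an essential $x$. By Lemmas \ref{lem:fourier} and \ref{lem:rev}, this does not depend on the orientation.

Let $\soc_iX$ be the sum of the submodules of $X$ isomorphic to $S_i$. Choose an orientation in which $i$ is a source. Then (a) shows that $X/\soc_iX$ is good if $X$ is. Dually, so is the kernel of the map from $X$ to its largest quotient that is a sum of copies of $S_i$. If $\soc_iX=0$, then (b) shows that the reflection $\Sigma_iX$ is good. Here $\Sigma_i$ replaces $X_i$ by $\coker(X_i\to X_{i-1}\oplus X_{i+1})$; see \cite{BaK}. All three operations are dominant on the varieties $\Lambda_x$, so they take general points to general points.

For good $X$ let $\tang(X)\subset\Ext^1(X,X)$ consist of the first order deformations tangent to $C_x$. For every orientation $\Omega$, it is the kernel of the restriction map to $\Ext^1_\Omega(X,X)$. It is preserved by $\Sigma_i$.

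\section{Proof of $\prop(\mm)$ by induction}\label{sec:ind}

We first show that certain deformations of a good module lie in $\tang(X)$. We then show that a failure of $\prop(\mm)$ produces one of these deformations outside $\tang(X)$.

\subsection{Deformations that factor through a string}
Let $D$ be the bounded derived category of graded $\cc[x,y]$-modules with finite dimensional cohomology. It is $2$-Calabi--Yau, and the $S_i$ are spherical. The spherical twist, or its inverse, is an autoequivalence $\Sigma_i$ of $D$ \cite{ST} that agrees with the reflection on modules with $\soc_i=0$.

A module is \emph{thin} if it is indecomposable and its graded pieces have dimension at most one. Its support is then an interval, and on each edge of this interval exactly one of $x$ and $y$ is nonzero. If $i$ is an endpoint of the support of a thin module $N$, then
\begin{equation}\label{eq:end}
\Ext^1(S_i,N)=\Ext^1(N,S_i)=0 .
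\end{equation}
A \emph{string} is an object $I\in D$ whose only cohomology modules are $N_1=H^{-1}(I)$ and $N_0=H^0(I)$, subject to the following conditions for some integer $\ell$. The module $N_1$ is zero or thin with support $[p,\ell]$. The module $N_0$ is zero or thin with support $[b,\ell]$, and $y=0$ on it.

\begin{lemma}\label{lem:string}
Let $X$ be good and let $I$ be a string. Then every composite $X\to I\to X[1]$ lies in $\tang(X)$.
\end{lemma}

\begin{proof}
Call an object $I\in D$ \emph{tame} if the conclusion holds for it and all good $X$. We use two rules.
\begin{itemize}
\item[(R)] Let $\Hom(S_i,I)=0$. Then $I$ is tame if $\Sigma_iI$ is tame, or if the cone of some map $S_i[1]\to I$ is tame.
\item[(R$^*$)] Let $\Hom(I,S_i[1])=0$. Then $I$ is tame if the fibre of some map $I\to S_i$ is tame.
\end{itemize}
To prove (R), let $\beta:X\to I\to X[1]$ be a composite and put $X'=X/\soc_iX$. The map $X\to I$ factors through $X'$, so we get a composite $\beta':X'\to I\to X'[1]$. Let $i$ be a source of $\Omega$. As a representation of $\Omega$, the module $X$ is the direct sum of $X'$ and the injective representation $\soc_iX$. So $\beta$ restricts to zero on $\Omega$ if $\beta'$ does. We may therefore assume that $\soc_iX=0$. Then we can apply $\Sigma_i$. Also, the map $I\to X[1]$ kills every map $S_i[1]\to I$, and so factors through its cone. This proves (R), and (R$^*$) is dual.

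We now use induction on $\dim N_0+\dim N_1$. Suppose that $N_0\ne0$ and $\Hom(N_1,S_b)=0$. Then $\Hom(I,S_b[1])=0$ by \eqref{eq:end}. The fibre of $I\to N_0\to S_b$ is a smaller string, and (R$^*$) applies.

So we may assume that $N_1\neq0$, and that either $N_0=0$ or $S_b$ is a quotient of $N_1$. In the latter case $p\le b$.

If $N_0=N_1=S_\ell$, then either $I$ splits into two smaller strings or $\Hom(S_\ell,I)=0$. In the second case we apply (R) to $N_1[1]\to I$. In all remaining cases $\Hom(S_p,N_0)=0$, and so $\Hom(S_p,I)=0$ by \eqref{eq:end}.

If $S_p$ is a submodule of $N_1$, the cone of $S_p[1]\to I$ is a smaller string. Otherwise $x$ is nonzero on $N_1$ in degree $p$. Then $S_{p+1}$ is not a quotient of $N_1$, so $N_0$ does not begin at $p+1$. Hence $\Sigma_p$ deletes the vertex $p$ from $N_1$, and either deletes it from $N_0$ or leaves $N_0$ unchanged. So $\Sigma_pI$ is a smaller string. In both cases (R) applies.
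\end{proof}

\subsection{The cone of $c$}\label{sec:cone}
From now on the orientation is linear. We assume that every summand $(b,t)$ of $V$ has $b\equiv0$ and $t\equiv1$ modulo $3$, and that summands with the same $b$ have the same colour. Let $y\in A_1$ be general.

Let $V^\flat\supset V$ be obtained by replacing each $(b,t)$ by $(b-1,t)$. The matrix $(y_{uv})$ defines an action of $y$ on $V^\flat$. It also defines an odd map $c^\flat:V^\flat\to V$ that commutes with $y$. Its composites with the inclusion $V\subset V^\flat$, in either order, are $xy$. By \eqref{eq:hom} and our assumptions,
\begin{equation}\label{eq:flat}
\Hom(V^\flat,\tau V)=A,\qquad \Hom(V^\flat,V)_1=\End(V)_1,\qquad \Hom(V,\tau V^\flat)_1=A_1 .
\end{equation}
In the derived category $D_x$ of graded $\cc[x]$-modules, consider the triangle
\[
V^\flat\xrightarrow{\ c^\flat\ }V\xrightarrow{\ \kappa\ }C\xrightarrow{\ \partial\ }V^\flat[1].
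\]
We colour $C$ so that $\kappa$ is even and $\partial$ is odd. The operator $y$ acts on the triangle. The inclusion $V\subset V^\flat$ is a null homotopy of $xy$ on $C$.

\begin{lemma}\label{lem:cone}
The object $C$ of $D_x$ is a direct sum of coloured, $y$-stable summands of the form
\[
I=(p_0,p_1)[1]\oplus\dots\oplus(p_{j-1},p_j)[1],\qquad j\ge0,
\]
possibly with one further summand $(b,p_j)$. Each $I$, with its action of $y$, underlies a string in $D$.
\end{lemma}

\begin{proof}
We have $C\cong\coker c^\flat\oplus(\ker c^\flat)[1]$. If $s\equiv0$ modulo $3$, then $x:V^\flat_{s-1}\to V^\flat_s$ is bijective and $x:V_{s-1}\to V_s$ is injective. It follows that the summands $(b,t)$ of the cokernel have $b\equiv0$ and $t\not\equiv0$, and that the summands $(p,t)$ of the kernel have $p\not\equiv0$.

Each matrix component of $y:C\to\tau C$ is killed by $x$. By \eqref{eq:hom} and the congruences above, a nonzero component is of one of the two kinds
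\[
(s,t)[1]\to S_s[1]\to\tau(p,s)[1],\qquad (b,s)\to S_s[1]\to\tau(p,s)[1].
\]
So $y$ is induced by odd linear maps
\[
y_s:\Hom(C,S_s[1])^*\longrightarrow\Hom(S_s[1],\tau C).
\]
The source of $y_s$ has a basis indexed by the summands $(s,t)[1]$ and $(b,s)$. Its target has a basis indexed by the summands $(p,s)[1]$.

Choose a large integer $L$. Form a $\cc[x]$-module $\widetilde N$ from $\ker c^\flat$ by adding one summand $(s,L+b)$ for each summand $(b,s)$ of the cokernel, with the colours they have in $C$. Let $y$ act on $\widetilde N$ by sending generators to socle elements according to the $y_s$. Then $xy=yx=0$. So $\widetilde N$ is a direct sum of coloured thin modules, by the classification of modules over string algebras \cite{GP,BR}. In other words, an even automorphism of the $\cc[x]$-module $\widetilde N$ makes all the $y_s$ partial permutation matrices.

This automorphism acts on the sources and targets of the $y_s$ as some even automorphism of $C$ does. Indeed, the maps that act nontrivially on the source of $y_s$ form the chain
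\[
(b,s)\to(b-1,s)\to\cdots\to(s,t)[1]\to(s,t-1)[1]\to\cdots
\]
for $C$, and the corresponding chain of surjections for $\widetilde N$. On the target they are the inclusions $(p,s)\to(p-1,s)$ in both cases. A map between non-isomorphic summands acts on at most one of these spaces.

After this change of basis, $C$ splits into chains of summands of the stated form. Finally, represent $I$ by a complex of projective $\cc[x]$-modules and $y$ by a chain map. This gives an object of $D$, and its cohomology modules are those of a string.
\end{proof}

\subsection{Proof of Proposition \ref{prop:nec}}
The substitution of Lemma \ref{lem:stretch} changes neither $\prec$ nor $B$, and so it does not affect \eqref{eq:W}. It thus suffices to prove \eqref{eq:W} for an essential point that satisfies the assumptions of \S\ref{sec:cone}. We use induction on the number of summands.

Let $\Delta$ be a summand with the smallest $b$, and with the smallest $t$ among those. Write $V=\Delta^m\oplus V'$, where $V'$ has no summand $\Delta$. By (a), $V'$ is essential, so it satisfies \eqref{eq:W}. The submodule $\Delta^m$ is stable under $y$ and $\End(V)$. Hence
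\begin{equation}\label{eq:ind}
A_0=\Hom(V,\tau\Delta^m)_0+A_1c+[\End(V)_1,y].
\end{equation}

Suppose that \eqref{eq:W} fails. By duality there is a nonzero even $\beta\in\Ext^1_{\cc[x]}(V,V)$ that annihilates $cA_1$, $A_1c$ and $[\End(V)_1,y]$. By \eqref{eq:ind}, its restriction to $\Delta^m$ is nonzero. By \eqref{eq:hom} and \eqref{eq:flat}, it satisfies
\[
\beta c^\flat=0,\qquad y\beta=\beta y\qquad\text{in }D_x .
\]
So $\beta=\phi\kappa$ for an even $\phi:C\to V[1]$. Moreover $y\phi-\phi y$ kills $\kappa$, so
\[
y\phi-\phi y=a\partial\qquad\text{for some }a\in A_0 .
\]
We may change $a$ by an element of $A_1c$ without changing $a\partial$. Replacing $\phi$ by $\phi+g\partial$, with $g\in\End(V)_1$, changes $a$ by $[y,g]$. By \eqref{eq:ind} we may therefore assume that $a$ maps into $\tau\Delta^m$.

Decompose $C$ as in Lemma \ref{lem:cone}, and write $\beta=\sum_I\phi_I\kappa_I$. Choose $I$ so that $\phi_I\kappa_I$ is nonzero on $\Delta^m$. Then there is a nonzero even map $\Delta\to I$.

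Write $\Delta=(b_\Delta,t_\Delta)$. A nonzero map from $\Delta$ to $(p_i,p_{i+1})[1]$ requires $p_i\le t_\Delta<p_{i+1}$, and a nonzero map to $(b,p_j)$ requires $p_j\le t_\Delta$. So $\Hom(\Delta,I)$ is one dimensional, and hence even. The restriction of $a\partial$ to $I$ is an odd element of
\[
\Hom(I,\tau\Delta^m[1])=\Hom(\Delta^m,I)^*,
\]
so it is zero. Thus both $\kappa_I$ and $\phi_I$ commute with $y$ in $D_x$.

For objects $J,J'$ of $D$, the Koszul resolution in $y$ gives an exact sequence
\[
\Hom_D(J,J')\longrightarrow\Hom_{D_x}(J,J')\xrightarrow{\ [y,\,\cdot\,]\ }\Hom_{D_x}(J,\tau J').
\]
Hence $\kappa_I$ and $\phi_I$ lift to morphisms $X\to I\to X[1]$ in $D$, where $X=(x,y)$. The module $X$ is good and $I$ is a string. By Lemma \ref{lem:string} the composite lies in $\tang(X)$, so its restriction to $D_x$ is zero. But this restriction is $\phi_I\kappa_I\ne0$. This contradiction proves \eqref{eq:W}. \qed

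\subsection{Conclusion}
Propositions \ref{prop:sheaf}, \ref{prop:suff} and \ref{prop:nec} are now proved, and Theorems \ref{thm:main} and \ref{thm:comp} follow by \S\ref{sec:comp}.

The first assertion of Corollary \ref{cor} is clear from Theorem \ref{thm:main}. For the second, suppose that the contragredient of $Z(\mm)$ has a symplectic model, and let $X=(x,y)$ be general in $\Lambda_\mm$. By \S\ref{sec:good}, the Jordan type of $y$ is that of a general point of $C_x$. By \cite{MW} this is the Langlands multisegment of $Z(\mm)$. Since $r(\mm)=0$, the map $x:V^0\to V^1$ is an isomorphism of $\cc[y]$-modules of degree one. So this multisegment has the form $\mathfrak n+\nu\mathfrak n$, and the same is then true for the contragredient.

\end{document}
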